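\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\def\al{\alpha}
\def\be{\beta}
\def\de{\delta}
\def\om{\omega}
\def\si{\sigma}
\def\vep{\varepsilon}
\def\La{\Lambda}
\def\tM{\widetilde M}
\def\cA{\mathcal A}
\def\cC{\mathcal C}
\def\cE{\mathcal E}
\def\tE{\widetilde{\mathcal E}}
\def\cS{\mathcal S}
\def\cX{\mathcal X}
\def\cZ{\mathcal Z}
\def\fn{\mathfrak n}
\def\bE{\mathbb E}
\def\bG{\mathbb G}
\def\bhG{\widehat{\mathbb G}}
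\def\oti{\otimes}

\begin{document}
\title[Actions of amenable tensor categories]{Classification of actions of amenable tensor categories and discrete Kac algebras on injective factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify arbitrary actions of an amenable rigid C$^*$-tensor category on injective factors of type II$_\infty$ and III. The complete invariant is the category of intertwiners of the canonical extension, together with the dual flow. No freeness is assumed, and no condition is imposed on the modular part. This proves the conjecture of Masuda and Tomatsu on actions of amenable discrete Kac algebras for all injective factors. It also classifies amenable finite index inclusions of injective type III factors.
\end{abstract}
\maketitle

\section*{Introduction}

Actions of discrete amenable groups on injective factors are classified up to cocycle conjugacy \cite{C1,J,Oc,KST,KtST}. The invariants record how the canonical extension of an action moves the center of the core, and which group elements become inner on the core. The problem is harder for a discrete Kac algebra or a tensor category, because the action then consists of endomorphisms. Their extensions need not preserve the center of the core. Moreover the \emph{modular part}, formed by the endomorphisms that become inner, need not be a normal subcategory.

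Let us review the known results. Masuda and Tomatsu \cite{MT} classified two kinds of actions of an amenable discrete Kac algebra on an injective factor: centrally free actions, and actions with normal modular part. They constructed actions of the duals of $S_3$ and $S_4$ that belong to neither class, and they conjectured a complete invariant for general actions \cite[Conjecture 7.2]{MT}. For tensor categories, Izumi \cite{Iz2} and Masuda \cite{M} derived uniqueness theorems on the injective III$_1$ factor from Popa's work on subfactors \cite{P1,P2}. Tomatsu \cite{T} then classified centrally free actions of all amenable rigid C$^*$-tensor categories. On an injective factor, these three results concern actions with trivial modular part.

We remove all such restrictions. To an action $\al$ on $M$ we attach the spaces $D_\al(X,Y)$ of intertwiners from $\widetilde\al_X$ to $\widetilde\al_Y$ in the core $\tM$. They form a tensor category on which the dual flow $\theta$ acts. The endomorphism algebra of its unit is $Z(\tM)$. Our first main result is the following (Theorem \ref{thm:main} and Corollary \ref{cor:cat}).

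\begin{mthm}
Let $\al$ and $\be$ be actions of an amenable rigid C$^*$-tensor category $\cC$, with countably many simple objects, on injective factors of type {\rm II}$_\infty$ or {\rm III}. They are cocycle conjugate if and only if there is a $\theta$-equivariant isomorphism $D_\al\to D_\be$ that respects the morphisms of $\cC$. Every such isomorphism is induced by a cocycle conjugacy.
\end{mthm}

Let $\al$ be an action of a discrete Kac algebra $\bhG$ on $M$, and put $R_\al:=\tM'\cap(\tM\rtimes_{\widetilde\al}\bhG)$. This algebra carries the flow $\theta$, the dual action, and the adjoint action $\gamma^\al$ of the implementing unitaries. Our second main result is the conjecture of Masuda and Tomatsu (Theorem \ref{thm:kac}).

\begin{mthm}
Two actions $\al,\be$ of an amenable discrete Kac algebra on an injective factor $M$ are strongly cocycle conjugate if and only if there is an isomorphism $R_\al\to R_\be$ that is the identity on $Z(\tM)$ and intertwines the flows, the dual actions and the adjoint actions.
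\end{mthm}

We also classify minimal actions of compact groups with infinite fixed point algebra (Corollary \ref{cor:min}), and amenable subfactors of injective type III factors (Corollary \ref{cor:sub}). Unlike the classifications in \cite{Loi,P2,W}, the latter needs no assumption relating the two flows of weights, or the type II and type III graphs.

As in \cite{MT,T}, the proof consists of an approximate existence theorem and an approximate uniqueness theorem. However, we construct no Rohlin towers. Amenability is used only through Kesten's criterion, which is insensitive to the modular part. For uniqueness we combine it with the random sums of Haagerup \cite{H1}. For existence we apply it to a relative version of the Longo--Rehren object \cite{LR}, and use Connes' trick with spectral projections \cite{C2}. Houdayer and Marrakchi \cite{HM} have recently used equivariant correspondences and Haagerup's techniques in a related way for group actions on II$_1$ factors. Injectivity enters through the classification of injective factors and through the results of \cite{MT2} on single endomorphisms.

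The paper is organized as follows. Section 1 introduces the invariant and the asymptotic intertwiners. Sections 2 and 3 prove uniqueness and existence. Section 4 combines them by a Baire category argument. Section 5 contains the applications, and Section 6 records two questions that remain.

\section{Preliminary}

\subsection{Notation and terminology}
All factors have separable predual. Until Section 5, $M$ is an infinite factor. Let $\End(M)_0$ be the category of endomorphisms with finite index, with intertwiner spaces $(\rho,\rho')$ and dimension $d(\rho)$. Put $\nu(\rho):=\dim(\id,\rho)$. We form direct sums and subobjects as possibly non-unital homomorphisms $M\to M_n(M)$. Since $M$ is infinite, these are equivalent to endomorphisms.

Let $R_\rho\in(\id,\bar\rho\rho)$ and $\bar R_\rho\in(\id,\rho\bar\rho)$ be the isometries of a standard solution of the conjugate equations. The standard left inverse is $\phi_\rho(x)=R_\rho^*\bar\rho(x)R_\rho$, and $\phi_{\rho\rho'}=\phi_{\rho'}\phi_\rho$. The trace $\Tr:=d(\rho)\phi_\rho$ on $(\rho,\rho)$ makes each intertwiner space a Hilbert space. The Frobenius maps
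\begin{equation}\label{eq:frob}
\begin{aligned}
(\rho,\kappa\rho')\ni T&\mapsto d(\kappa)^{1/2}R_\kappa^*\bar\kappa(T)\in(\bar\kappa\rho,\rho'),\\
(\rho,\rho'\kappa)\ni T&\mapsto d(\kappa)^{1/2}\rho'(\bar R_\kappa^*)T\in(\rho\bar\kappa,\rho')
\end{aligned}
\end{equation}
are unitary; see \cite[Chapter 2]{NT}.

\subsection{Canonical extensions}
Let $\tM$ be the core of $M$, with trace $\tau$, dual flow $\theta$ and center $\cZ$. We write $\|\cdot\|_\tau$ for the norm of $L^2(\tM,\tau)$ and put $\fn:=\tM\cap L^2(\tM,\tau)$. Let $h_\psi$ be the Haagerup density of $\psi\in M_*$.

Izumi's canonical extension \cite{Iz} extends $\rho\in\End(M)_0$ to $\tM$ by sending $h_\psi$ to $d(\rho)h_{\psi\circ\phi_\rho}$. We denote it again by $\rho$, and write $(\rho,\rho')^\sim$ for the intertwiners in $\tM$. The extension respects composition and commutes with $\theta$. It satisfies $\tau\circ\rho=d(\rho)\tau$, and $(\rho,\rho')$ is the $\theta$-fixed part of $(\rho,\rho')^\sim$. The formula for $\phi_\rho$ defines a faithful normal left inverse on $\tM$.

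An endomorphism is \emph{modular} if its extension is inner. Let $P_\rho\in(\rho,\rho)$ be the projection onto the sum of the modular irreducible summands of $\rho$. Then
\begin{equation}\label{eq:P}
P_\rho=\sum_kT_kT_k^*,\qquad \Tr(P_\rho)\ge\nu(\rho),
\end{equation}
for finitely many isometries $T_k\in(\id,\rho)^\sim$.

Fix a free ultrafilter $\om$ on $\mathbb N$. Let $M^\om$ be the Ocneanu ultrapower and $M_\om$ the asymptotic centralizer. We use the following part of the main theorem of \cite{MT2}.

\begin{thm}[Masuda--Tomatsu]\label{thm:MT}
Let $M$ be injective and $\rho\in\End(M)_0$.
\begin{enumerate}
\item Suppose $\rho|_\cZ=\id$. Then for each $n$ there are isometries $v_1^n,\dots,v^n_{\lfloor d(\rho)\rfloor}\in M$ with orthogonal ranges such that
$\lim_n\|v_i^n\psi-d(\rho)(\psi\circ\phi_\rho)v_i^n\|=0$ for all $\psi\in M_*$. If $\rho$ is an automorphism, it is approximately inner.
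\item If $\rho$ fixes $M_\om$ pointwise, then $\rho$ is modular.
\end{enumerate}
\end{thm}

\subsection{Amenable systems}
\begin{defn}
A \emph{system} on $M$ is a family $\al=(\al_s)_{s\in\cS}$ in $\End(M)_0$, indexed by a countable set with an involution, such that $\al_{\bar s}$ is conjugate to $\al_s$. It is \emph{amenable} if, for every finite $F=\bar F\subset\cS$, the endomorphism $\rho=\id\oplus\bigoplus_{s\in F}\al_s$ satisfies
\[
\limsup_n\nu(\rho^n)^{1/n}=d(\rho).
\]
\end{defn}

For a word $X=s_1\cdots s_k$, put $\al_X:=\al_{s_1}\cdots\al_{s_k}$ and $\bar X:=\bar s_k\cdots\bar s_1$, with $\al_\emptyset=\id$. We write $d(X),\nu(X),\phi_X,R_X,P_X$ for the data of $\al_X$.

The condition above is Kesten's criterion for amenability of a fusion algebra \cite{HI}, \cite[Section 2.7]{NT}. An \emph{action} of a rigid C$^*$-tensor category $\cC$ with simple unit is a unitary tensor functor $\cC\to\End(M)_0$. It gives a system indexed by $\Irr(\cC)$. If $\cC$ is amenable, this system is amenable and has the same dimensions as $\cC$. Indeed, the functor cannot increase $d$ or decrease $\nu$, while $\nu(\rho^n)\le d(\rho)^n$.

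\begin{defn}
Put $D_\al(X,Y):=(\al_X,\al_Y)^\sim$. Let $\be$ be a system on a factor $N$ with the same index set. An \emph{isomorphism} $\Psi\colon D_\al\to D_\be$ is a family of linear bijections $D_\al(X,Y)\to D_\be(X,Y)$ that
\begin{itemize}
\item preserves products and adjoints, and commutes with $\theta$;
\item commutes with the inclusions $D(X,Y)\subset D(XU,YU)$;
\item satisfies $\Psi(\al_U(T))=\be_U(\Psi(T))\in D_\be(UX,UY)$.
\end{itemize}
\end{defn}

Such a $\Psi$ is normal and restricts to an isomorphism of the ordinary intertwiner categories. Hence it preserves standard solutions, $d$ and $\nu$, and it intertwines the left inverses on $D(X,X)$.

Let $\si\colon M\to N$ be an isomorphism and $v=(v_s)_s$ a family of unitaries in $N$. Put $\al'_s=\si\al_s\si^{-1}$, and define $v_\emptyset=1$ and $v_{XY}=v_X\al'_X(v_Y)$. The pair $(v,\si)$ carries $\al$ to the system $\be_s=\Ad v_s\circ\al_s'$, and it \emph{induces} the isomorphism
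\begin{equation}\label{eq:induce}
D_\al\to D_\be,\qquad T\mapsto v_Y\si(T)v_X^*.
\end{equation}

The next lemma is our only use of amenability. Given operators $L_s$, we put $L_{s_1\cdots s_k}:=L_{s_k}\cdots L_{s_1}$.

\begin{lem}\label{lem:kesten}
Let $\al$ be amenable, $F=\bar F$ finite and $0<\de<1$. There exist $n_0$ and $c>0$ with the following property. Let $L_s$, $s\in F$, be contractions on a Hilbert space. Let $\xi_0$ be a unit vector such that
\[
\re\langle L_X\xi_0,\xi_0\rangle\ge\nu(X)/d(X)-c
\]
for all words $X$ in $F$ of length at most $n_0$. Then some convex combination $\xi$ of these vectors $L_X\xi_0$ satisfies $\|\xi\|\ge c$ and $\re\langle L_s\xi,\xi\rangle\ge(1-\de)\|\xi\|^2$ for all $s\in F$.
\end{lem}
\begin{proof}
Let $\rho=\id\oplus\bigoplus_F\al_s$ and $d=d(\rho)$. Put $L=d^{-1}(1+\sum_Fd(s)L_s)$ and $\eta=\de^2/(2d^2)$. The variance identity for a convex combination gives
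\[
\|L\xi\|^2\le\|\xi\|^2-d^{-2}\|\xi-L_s\xi\|^2.
\]
So $\|L\xi\|\ge(1-\eta)\|\xi\|$ implies $\|\xi-L_s\xi\|\le\de\|\xi\|$.

Choose $n_0$ with $c:=\nu(\rho^{n_0})/(2d^{n_0})>(1-\eta)^{n_0}$. Expanding $L^{n_0}$, we get $\re\langle L^{n_0}\xi_0,\xi_0\rangle\ge2c-c=c$. Hence $\|L^n\xi_0\|\ge c$ for $n\le n_0$, and $\|L^{n+1}\xi_0\|\ge(1-\eta)\|L^n\xi_0\|$ for some $n<n_0$. Take $\xi=L^n\xi_0$.
\end{proof}

\subsection{Asymptotic intertwiners}
Let $\cA(\rho,\rho')$ be the space of bounded sequences $(x_n)$ in $M$ such that
\begin{equation}\label{eq:A}
\lim_{n\to\om}\|x_n\rho(a)-\rho'(a)x_n\|_\tau=0\quad\text{for all }a\in\fn,
\end{equation}
modulo the sequences tending $*$-strongly to $0$ along $\om$. Put $A:=\cA(\id,\id)$.

By \eqref{eq:A}, these sequences normalize the null sequences of $\tM$. So they define elements of both $M^\om$ and $\tM^\om$. In particular, unitaries in $\cA(\rho,\rho')$ have unitary representing sequences. In $\tM^\om$ we have
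\[
x\rho(b)=\rho'(b)x\quad\text{for }x\in\cA(\rho,\rho'),\ b\in\tM.
\]
The spaces $\cA(\rho,\rho')$ form a $*$-category, and
\[
(\rho,\rho')\subset\cA(\rho,\rho')\subset\cA(\rho\kappa,\rho'\kappa),\qquad
\kappa(\cA(\rho,\rho'))\subset\cA(\kappa\rho,\kappa\rho').
\]
It follows that $\phi_\rho$ maps $\cA(\rho,\rho)$ into $A$.

The weak limit of $x\in\cA(\rho,\rho)$ lies in $(\rho,\rho)$, and we let $\Tr(x)$ be its trace. Put $\|x\|_2:=\Tr(x^*x)^{1/2}$. For $T\in(\rho,\rho)$ we have $\tau(T\rho(a^*a))=\Tr(T)\|a\|_\tau^2$, as one checks on projections. Therefore
\[
\|x\|_2=\lim_{n\to\om}\|x_n\rho(a)\|_\tau\quad\text{for }x\in\cA(\rho,\rho'),\ a\in\fn,\ \|a\|_\tau=1.
\]
Thus $\|x\|_2=\|x^*\|_2$, and $\Tr$ is faithful. The norm depends on the space in which $x$ is regarded. Both the inclusion into $\cA(\rho\kappa,\rho'\kappa)$ and the map $\kappa$ multiply $\|x\|_2^2$ by $d(\kappa)$.

We will use the usual \emph{diagonal argument} \cite[Chapter 5]{Oc}. If countably many $\|\cdot\|_2$-conditions on uniformly bounded unknowns can be met approximately, finitely many at a time, then they can all be met exactly. It applies here because \eqref{eq:A} need only be checked on a countable dense subset of $\fn$. In particular the unit ball of $\cA(\rho,\rho)$ is $\|\cdot\|_2$-complete, so $\cA(\rho,\rho)$ is a finite von Neumann algebra.

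\begin{lem}\label{lem:predual}
Let $(x_n)$ be a bounded sequence in $M$ with
\[
\lim_{n\to\om}\|d(\rho)x_n(\psi\circ\phi_\rho)-d(\rho')(\psi\circ\phi_{\rho'})x_n\|=0\quad\text{for all }\psi\in M_*.
\]
Then $(x_n)\in\cA(\rho,\rho')$. In particular $M_\om\subset A$.
\end{lem}
\begin{proof}
Let $h=h_\psi$ with $\psi\ge0$. Then $x_n\rho(h)-\rho'(h)x_n$ tends to $0$ in Haagerup's $L^1(M)$, hence in measure. Multiplying by resolvents on both sides, we obtain the same convergence with $(1+h)^{-1}$ in place of $h$. Polynomial approximation then gives it for $f(h)$, where $f\in C_c(0,\infty)$.

The support of $f(h)$ has finite trace. So the corresponding differences are bounded and have supports of bounded trace, and \eqref{eq:A} holds for $a=f(h)$. The span of the $h_\psi$ is an $M$-module, so the elements $f(h_\psi)$ generate $\tM$ as a von Neumann algebra. The $*$-algebra they generate is therefore $\|\cdot\|_\tau$-dense in $\fn$, and \eqref{eq:A} follows.
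\end{proof}

\section{Vanishing of asymptotic cocycles}

In this section $M$ is injective and $\al$ is an amenable system. We fix unitaries $u_s\in\cA(\al_s,\al_s)$, define $u_{XY}=u_X\al_X(u_Y)$, and assume that
\begin{equation}\label{eq:nat}
u_YT=Tu_X\quad\text{for all }T\in D_\al(X,Y).
\end{equation}
We will show that $u$ is a coboundary.

\subsection{Averaging over central sequences}
\begin{lem}\label{lem:free}
Let $\rho$ be irreducible and not modular. If $b\in\cA(\rho,\rho')$ satisfies $vb=b\rho(v)$ for all $v\in U(A)$, then $b=0$.
\end{lem}
\begin{proof}
By Theorem \ref{thm:MT}(2), some unitary $(w_k)\in M_\om$ is not fixed by $\rho$. Since $\rho$ is irreducible, $y_k:=(w_k-\rho(w_k))(w_k-\rho(w_k))^*$ converges weakly along $\om$ to a scalar $\lambda>0$.

Fix $a\in\fn$ with $\|a\|_\tau=1$. For each $n$ choose $k(n)$ so that $v_n:=w_{k(n)}$ commutes up to $1/n$ with the first $n$ terms of a dense sequence in $\fn$, and
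\[
\|[v_n,b_n]\rho(a)\|_\tau<1/n,\qquad
|\langle(y_{k(n)}-\lambda)\rho(a),b_n^*b_n\rho(a)\rangle|<1/n.
\]
Then $v=(v_n)\in U(A)$ commutes with $b$. Hence $b(v-\rho(v))=0$, and
$0=\|b(v-\rho(v))\|_2^2=\lambda\|b\|_2^2$.
\end{proof}

\begin{lem}\label{lem:avg}
Given finitely many words $U$ and $\eta>0$, there is a finitely supported symmetric probability measure $\mu$ on $U(A)$ such that, for these words,
\[
\Big\|\int va\,\al_U(v^*)\,d\mu(v)-P_U\Big\|_2<\eta\quad\text{for }a=1\text{ and }a=u_U.
\]
\end{lem}
\begin{proof}
The formula $\Pi(v)a=va\,\al_U(v^*)$ defines a unitary representation of $U(A)$ on $L^2(\cA(\al_U,\al_U))$. For $T\in D_\al(\emptyset,U)$ we have $u_UT=T$ and $\al_U(v)T=Tv=vT$. By \eqref{eq:P}, it follows that $aP_U=P_U$ and that $P_U$ is fixed by $\Pi$.

Let $b$ be the element of minimal norm in the closed convex hull of the orbit of $a-P_U$. It is bounded, it is fixed by $\Pi$, and $bP_U=0$. If $\rho$ is irreducible and not modular and $r\in(\rho,\al_U)$, then $br=0$ by Lemma \ref{lem:free}. Hence $b=0$.

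Thus $a-P_U$ is orthogonal to the fixed vectors. Passing to a direct sum of these representations, we find one finitely supported $\mu_0$ with $\|\Pi(\mu_0)(a-P_U)\|_2<\eta$ for all our pairs $(U,a)$. Take $\mu=\check\mu_0*\mu_0$.
\end{proof}

\begin{lem}\label{lem:family}
For every finite $F\subset\cS$ and $\de>0$ there are $x_1,\dots,x_l\in A$ with
\[
\Big\|\sum_jx_j^*x_j-1\Big\|_2<\de,\quad\Big\|\sum_jx_jx_j^*-1\Big\|_2<\de,\quad
\sum_j\|u_s\al_s(x_j)-x_j\|_2^2<\de
\]
for all $s\in F$.
\end{lem}
\begin{proof}
We may assume $F=\bar F$. Put $L_Xx:=\phi_X(u_X^*x)$ for $x\in A$. These maps are contractions of $L^2(A)$, they satisfy $L_{XY}=L_YL_X$, and
\begin{equation}\label{eq:def}
\|u_s\al_s(x)-x\|_2^2=2d(s)\big(\|x\|_2^2-\re\langle L_sx,x\rangle\big).
\end{equation}
For words $X,Y$, put $U=X\bar Y$ and $r=\al_X(R_Y)\in(\al_X,\al_{UY})$. Then
\[
\phi_X(a)\phi_Y(b)=\phi_X(ar^*\al_U(b)r),\qquad \al_U(u_Y)r=u_U^*ru_X,
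\]
the latter by \eqref{eq:nat}. Every $v\in U(A)$ commutes with $r$. Therefore
\begin{align*}
(L_Xv)(L_Yv)^*&=\phi_X\big(u_X^*r^*\,[v\al_U(v^*)]\,u_U^*ru_X\big),\\
(L_Xv)^*(L_Yv)&=\phi_X\big(r^*\,[v^*u_U\al_U(v)]\,r\big).
\end{align*}
Integrate against the symmetric measure $\mu$ of Lemma \ref{lem:avg}. Both brackets become close to $P_U$. Now $P_Uu_U^*=P_U$, and $u_X$ commutes with $r^*P_Ur\in(\al_X,\al_X)$. So both integrals are $\|\cdot\|_2$-close to the \emph{scalar} $\phi_X(r^*P_Ur)$. For $Y=\emptyset$, this scalar is $\phi_X(P_X)\ge\nu(X)/d(X)$.

Choose $\de'$ with $2d(s)\de'<\de$ for $s\in F$, and take $n_0,c$ from Lemma \ref{lem:kesten} for $(F,\de')$. Choose $\mu$ so that the errors above are less than $\min(c,c^2\de/2)$ for all words $X,Y$ in $F$ of length at most $n_0$. Apply Lemma \ref{lem:kesten} to the Hilbert space $L^2(\mu;L^2(A))$ and the vector $\xi_0(v)=v$. We obtain a convex combination $\xi(v)=\sum c_XL_Xv$.

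Both $\int\xi\xi^*d\mu$ and $\int\xi^*\xi\,d\mu$ are at distance less than $c^2\de/2$ from scalars, and both have trace $\|\xi\|^2\ge c^2$. Let $v_j$ run over the support of $\mu$. By \eqref{eq:def}, the elements $x_j=\mu(\{v_j\})^{1/2}\xi(v_j)/\|\xi\|$ are as required.
\end{proof}

\subsection{The vanishing theorem}
\begin{thm}\label{thm:van}
There is $w\in U(A)$ with $u_s\al_s(w)=w$ for all $s\in\cS$.
\end{thm}
\begin{proof}
Consider the finite von Neumann algebra
\[
Q:=\{x\in M_2(A)\mid\Ad(\diag(1,u_s))(\al_s(x))=x\text{ for all }s\}.
\]
We must show that $e_{11}$ and $e_{22}$ are equivalent in $Q$. It suffices to prove $\Tr(z_1)=\Tr(z_2)$ for each central projection $\diag(z_1,z_2)$ of $Q$.

If $u_s\al_s(x)=x$ for all $s$, then $x\oti e_{21}\in Q$, so $z_2x=xz_1$. Fix $K,\eta>0$. By the diagonal argument, there are a finite set $F$ and a constant $C$ such that
\begin{equation}\label{eq:sat}
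\|z_2x-xz_1\|_2\le\eta+C\sum_{s\in F}\|u_s\al_s(x)-x\|_2\quad\text{for }x\in A,\ \|x\|\le K.
\end{equation}
Take the $x_j$ of Lemma \ref{lem:family} for $F$ and some $\de<1$. Put $y=\sum g_jx_j$, where the $g_j$ are independent standard complex Gaussian variables. Then
\[
\bE\Tr(|y|^4)=\Big\|\sum x_j^*x_j\Big\|_2^2+\Big\|\sum x_jx_j^*\Big\|_2^2\le8,\qquad
\bE\|u_s\al_s(y)-y\|_2^2<\de
\]
for $s\in F$.

Let $y_K=y\min(1,K|y|^{-1})$. Then $\|y-y_K\|_2^2\le K^{-2}\Tr(|y|^4)$. In any finite von Neumann algebra, $y\mapsto y_K$ is the nearest point projection in $\|\cdot\|_2$ onto the operator ball of radius $K$. So it is $1$-Lipschitz. It also commutes with homomorphisms and with multiplication by unitaries. Hence
\[
\|u_s\al_s(y_K)-y_K\|_2\le\|u_s\al_s(y)-y\|_2.
\]
Applying \eqref{eq:sat} to $y_K$, we obtain
\[
\Big(\sum_j\|z_2x_j-x_jz_1\|_2^2\Big)^{1/2}=\big(\bE\|z_2y-yz_1\|_2^2\big)^{1/2}\le\frac6K+\eta+C|F|\de^{1/2}.
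\]
The left side is at least $|\Tr(z_2\sum x_jx_j^*)^{1/2}-\Tr(z_1\sum x_j^*x_j)^{1/2}|$. Letting $\de\to0$ gives $|\Tr(z_2)^{1/2}-\Tr(z_1)^{1/2}|\le6/K+\eta$. Since $K$ and $\eta$ are arbitrary, the proof is complete.
\end{proof}

\section{Intertwining cocycles}

In this section $M$ is injective of type II$_\infty$ or III. We fix amenable systems $\al,\be$ on $M$ and an isomorphism $\Psi\colon D_\al\to D_\be$ with $\Psi|_\cZ=\id$. We first construct an infinite direct sum of endomorphisms that intertwines $\al$ and $\be$ exactly. We then cut it down.

\subsection{A balanced product category}
For a pair of words $\La=(X,Y)$, we also write $\La$ for the endomorphism $\be_X\al_Y$, and we put $m\La:=\al_{XY}$. For $\La'=(X',Y')$, let $\tE(\La,\La')\subset(\La,\La')^\sim$ be the $\si$-weakly closed span of the operators
\[
\Psi(T)\be_X(T'),\qquad T\in D_\al(X,X'),\ T'\in D_\al(Y,Y').
\]
These spaces form a $\theta$-invariant $*$-category $\tE$. It is stable under the operations $\La\mapsto\be_U\La$ and $\La\mapsto\La\al_U$. Let $\cE$ be its $\theta$-fixed part.

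\begin{lem}
The formula $m(\Psi(T)\be_X(T'))=T\al_X(T')$ defines a faithful normal $*$-functor $m\colon\tE\to D_\al$. It commutes with $\theta$ and preserves $\Tr$ on $\cE$. It satisfies $m(\be_U(f))=\al_U(m(f))$, and it commutes with the inclusions $\tE(\La,\La')\subset\tE(\La\al_U,\La'\al_U)$.
\end{lem}
\begin{proof}
On formal linear combinations, the formula respects products and adjoints. For $T\in D_\al(X,X)$ we have $\phi^\al_X(T)\in\cZ$, and $\Psi$ is the identity on $\cZ$. So
\[
\phi^\be_X(\Psi(T)\be_X(T'))=\Psi(\phi^\al_X(T))T'=\phi_X^\al(T\al_X(T')).
\]
The left inverses are faithful and normal. Thus $m$ preserves a faithful normal functional on the linking algebra of any finite set of objects. Hence $m$ is well defined and extends to an isomorphism of the weak closures. The displayed identity also gives the claim about $\Tr$. The remaining claims are checked on generators.
\end{proof}

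We adjoin to $\cE$ and $\tE$ the finite direct sums, and the subobjects given by projections in $\cE$. The category $\cE$ has finite dimensional morphism spaces, so it is semisimple with countably many simple objects.

Choose one simple object $\La$ in each isomorphism class, as a subobject of some pair of words. For each $\La$, choose an orthogonal basis of $(m\La,\id)$ whose elements $t$ satisfy $tt^*=d(\La)$. List all the resulting pairs $(\La,t)$ as $(W_i,t_i)$, $i\ge0$, with $W_0=\id$ and $t_0=1$. For every object $\La$ of $\cE$, the map
\begin{equation}\label{eq:univ}
\bigoplus_i\cE(\La,W_i)\to(m\La,\id),\qquad(f_i)\mapsto\sum_it_im(f_i)
\end{equation}
is unitary. This is the definition when $\La$ is simple, and the general case follows by additivity. Put $W=\diag(W_i)_i$. Endomorphisms of $M$ act entrywise on matrices.

\begin{lem}\label{lem:braid}
There are unitary matrices $\vep_X=(\vep_X^{ji})$ from $W\al_X$ to $\be_XW$, with entries $\vep_X^{ji}\in\cE(W_i\al_X,\be_XW_j)$ and finitely many non-zero entries in each row and column, such that $\vep_\emptyset=1$ and
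\begin{equation}\label{eq:braid}
\vep_{XY}=\be_X(\vep_Y)\vep_X,\qquad\vep_YW(T)=\Psi(T)\vep_X\quad\text{for }T\in D_\al(X,Y).
\end{equation}
\end{lem}
\begin{proof}
The Frobenius maps \eqref{eq:frob}, for $\be_X$ on the left and $\al_X$ on the right, preserve $\cE$ and are compatible with $m$. So \eqref{eq:univ} gives two unitaries, natural in $\La$:
\begin{align}
\bigoplus_j\cE(\La,\be_XW_j)&\to(m\La,\al_X),&(f_j)&\mapsto\sum_j\al_X(t_j)m(f_j),\label{eq:left}\\
\bigoplus_i\cE(\La,W_i\al_X)&\to(m\La,\al_X),&(f_i)&\mapsto\sum_it_im(f_i).\notag
\end{align}
By Yoneda's lemma, they differ by a unitary matrix $\vep_X$, characterized by
\begin{equation}\label{eq:char}
\sum_j\al_X(t_j)m(\vep_X^{ji})=t_i\quad\text{for all }i.
\end{equation}
Its rows and columns are finite because $(m\La,\al_X)$ is finite dimensional. The matrix $\be_X(\vep_Y)\vep_X$ satisfies \eqref{eq:char} for the word $XY$. This proves the first identity.

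Next we show that \eqref{eq:left} remains injective when $\cE$ is replaced by $\tE$. Let $J$ be a finite set of indices, $\La_J=\bigoplus_{j\in J}\be_XW_j$, and $t$ the row $(\al_X(t_j))_{j\in J}$. The set
\[
\{g\in\tE(\La_J,\La_J)\mid t\,m(g)=0\}
\]
is a $\si$-weakly closed, $\theta$-invariant right ideal. It is generated by a $\theta$-fixed projection. That projection lies in $\cE$, so it vanishes by \eqref{eq:left}. If $f\in\tE(\La,\La_J)$ and $t\,m(f)=0$, then $ff^*$ lies in this ideal, so $f=0$.

Let $T\in D_\al(X,Y)$. Both $\vep_Y^{ji}W_i(T)$ and $\Psi(T)\vep_X^{ji}$ belong to $\tE(W_i\al_X,\be_YW_j)$. By \eqref{eq:char}, the map $(f_j)\mapsto\sum_j\al_Y(t_j)m(f_j)$ sends both columns to $Tt_i$. Hence they are equal.
\end{proof}

\subsection{Almost invariant projections}
Let $\mathcal N$ be the $*$-algebra of finitely supported matrices with entries in the spaces $\cE(W_i,W_j)$. It is an algebraic direct sum of matrix algebras, with the trace $\Tr$.

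\begin{lem}\label{lem:proj}
For every finite $F\subset\cS$ and $\de>0$ there is a non-zero projection $p\in\mathcal N$ with
\[
\|\be_s(p)\vep_sp\|_2^2\ge(1-\de)d(s)\Tr(p)\quad\text{for }s\in F.
\]
\end{lem}
\begin{proof}
We may assume $F=\bar F$. Put $L_Xa:=\phi^\be_X(\vep_Xa\vep_X^*)$ for $a\in\mathcal N$. These maps preserve positivity, are contractions of $L^2(\mathcal N)$, and satisfy $L_{XY}=L_YL_X$.

Let $p_0$ be the projection onto $W_0$. By \eqref{eq:braid}, $\vep_X^{00}T=\Psi(T)$ for $T\in(\id,\al_X)$. Thus
\[
\langle L_Xp_0,p_0\rangle=\|\vep_X^{00}\|_2^2/d(X)\ge\nu(X)/d(X).
\]
For any $\de'\in(0,1)$, Lemma \ref{lem:kesten} therefore gives a non-zero $a\in\mathcal N_+$ with
\[
\|\be_s(a)-\vep_sa\vep_s^*\|_2^2=2d(s)\big(\|a\|_2^2-\langle L_sa,a\rangle\big)\le2d(s)\de'\|a\|_2^2\qquad(s\in F).
\]
Let $\chi_t$ be the indicator function of $(\sqrt t,\infty)$. For positive $x,y$, Connes' inequality \cite[Section 1.2]{C2} states that
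\[
\int_0^\infty\|\chi_t(x)-\chi_t(y)\|_2^2\,dt\le\|x-y\|_2\|x+y\|_2.
\]
Also $\int_0^\infty\Tr(\chi_t(a))\,dt=\|a\|_2^2$. So some non-zero $p=\chi_t(a)$ satisfies
\[
\sum_{s\in F}d(s)^{-1}\|\be_s(p)-\vep_sp\vep_s^*\|_2^2\le2|F|\sqrt{2\de'}\,\Tr(p).
\]
Finally, $\|\be_s(p)\vep_sp\|_2^2=d(s)\Tr(p)-\frac12\|\be_s(p)-\vep_sp\vep_s^*\|_2^2$. Take $\de'$ small.
\end{proof}

\begin{thm}\label{thm:exist}
There are unitaries $u_X\in\cA(\al_X,\be_X)$ such that
\[
u_{XY}=\be_X(u_Y)u_X,\qquad u_YT=\Psi(T)u_X\quad\text{for }T\in D_\al(X,Y).
\]
\end{thm}
\begin{proof}
Fix $F$ and $\de<1$, and take $p$ from Lemma \ref{lem:proj}. Put $\rho=pW(\cdot)$ and $n=\lfloor d(\rho)\rfloor$, where $d(\rho)=\Tr(p)$. Replacing $(W,\vep,p)$ by a direct sum of copies, we may assume $n>1/\de$.

By \eqref{eq:braid} with $X=Y=\emptyset$, we have $\rho(z)=zp$ for $z\in\cZ$. Theorem \ref{thm:MT}(1) and Lemma \ref{lem:predual} then give $n$ isometries in $\cA(\id,\rho)$ with orthogonal ranges.

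For $e\in A$ and $\La=(X,Y)$, put $e_\La:=\be_X(e)\in\cA(\La,\La)$. Since $e$ commutes with $\tM$, we have $fe_\La=e_{\La'}f$ for the generators $f$ of $\tE(\La,\La')$, and hence for all its elements. So $e_\La$ is also defined for subobjects, and $\hat e:=\diag(e_{W_i})$ satisfies
\[
\hat ep=p\hat e,\qquad\vep_X\hat e=\be_X(\hat e)\vep_X.
\]
Since $M$ is McDuff, $A$ contains unital $n\times n$ matrix units $e_{kl}$. Put $E=p\hat e_{11}$. In the finite algebra $\cA(\id\oplus\rho,\id\oplus\rho)$, the projection $p$ is a sum of $n$ projections equivalent to $E$. It also dominates $n$ orthogonal projections equivalent to the unit of $A$. Comparing center valued traces, we find an isometry $V\in\cA(\id,\rho)$ with
\[
q:=VV^*\le E,\qquad\Tr(E-q)=d(\rho)/n-1<\de.
\]

Define contractions $u_X:=\be_X(V^*)\vep_XV\in\cA(\al_X,\be_X)$. Since $VT=\rho(T)V$, the second identity of \eqref{eq:braid} gives $u_YT=\Psi(T)u_X$ for all $T\in D_\al(X,Y)$. The operator $\be_s(p)\vep_sp$ intertwines the matrix units $\hat e_{kl}$ and $\be_s(\hat e_{kl})$. So for $s\in F$,
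\[
\|\be_s(E)\vep_sE\|_2^2=n^{-1}\|\be_s(p)\vep_sp\|_2^2\ge(1-\de)d(s).
\]
Consequently
\[
\|u_s\|_2=\|\be_s(q)\vep_sq\|_2\ge d(s)^{1/2}\big(\sqrt{1-\de}-2\sqrt\de\big).
\]
Moreover
\[
u_{sY}-\be_s(u_Y)u_s=\be_{sY}(V^*)\be_s(\vep_Y)(1-\be_s(q))\vep_sV,
\]
and so $\|u_{sY}-\be_s(u_Y)u_s\|_2^2\le d(Y)\big(d(s)-\|u_s\|_2^2\big)$.

Now let $F$ increase to $\cS$ and $\de\to0$. Apply the diagonal argument, with $T$ running over countable $*$-strongly dense subsets of the unit balls. We obtain contractions $u_X$ that satisfy both required identities, with $u_\emptyset=1$ and $\|u_s\|_2^2=d(s)$. The last equality forces each $u_s$, and hence each $u_X$, to be unitary.
\end{proof}

\section{Classification of amenable systems}

Let $M$ be injective of type II$_\infty$ or III, and let $\al$ be an amenable system on $M$. The $\tau$-preserving automorphisms of $\tM$ form a Polish group under pointwise $\|\cdot\|_\tau$-convergence on $\fn$. Let $G_0$ be the closure of $\{\Ad w\mid w\in U(M)\}$ in this group. Each element of $G_0$ commutes with $\theta$, preserves $\tau$ and fixes $\cZ$. So it is the canonical extension of an automorphism of $M$ \cite[Lemma 1.2]{MT}, which is approximately inner by Theorem \ref{thm:MT}(1). Put
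\[
G:=\Big(\prod_{s\in\cS}U(M)\Big)\rtimes G_0.
\]
This is a Polish group.

Let $\cX$ be the set of pairs $(\be,\Psi)$, where $\be$ is a system on $M$ and $\Psi\colon D_\al\to D_\be$ is an isomorphism with $\Psi|_\cZ=\id$. The group $G$ acts on $\cX$ by \eqref{eq:induce}.

Fix a countable dense subset of $\fn$. Fix also a countable $*$-strongly dense subset of the unit ball of each $D_\al(X,Y)$, containing $1$ if $X=Y$. For $a$ and $T$ in these sets, the vectors $\Psi(T)\be_X(a)$ embed $\cX$ into a countable power of $L^2(\tM)$, which is a Polish space. We give $\cX$ the relative topology. Convergence then means that the $\be_s(a)$ converge in $\|\cdot\|_\tau$ and that the chosen $\Psi(T)$ converge strongly. The orbit maps $G\to\cX$ are continuous.

\begin{lem}\label{lem:open}
For every $x\in\cX$, the map $G/G_x\to Gx$ is a homeomorphism.
\end{lem}
\begin{proof}
Let $x=(\be,\Psi)$ and suppose $g_nx\to x$. We will find $k_n\in G_x$ with $g_nk_n\to1$ along $\om$. Applied to every point of the orbit, this proves the lemma.

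For $w\in U(M)$, the element $k(w):=((\be_s(w)w^*)_s,\Ad w)$ lies in $G_x$. Approximate the $G_0$-component of $g_n$ by some $\Ad w_n$. If the approximation is close enough, the resulting elements $g_n'$ satisfy $g_ng_n'^{-1}\to1$ and $g_n'x\to x$.

The element $u_n:=g_n'k(w_n)^{-1}$ lies in $\prod_sU(M)$, and $u_nx\to x$. Hence $u_s:=(u_{n,s})_n$ is a unitary in $\cA(\be_s,\be_s)$. These unitaries satisfy \eqref{eq:nat} for $\be$, first on the chosen dense sets and then everywhere by continuity.

Theorem \ref{thm:van} gives a unitary $w'=(w_n')\in A$ with $u_s\be_s(w')=w'$ for all $s$. This says that $u_nk(w_n')\to1$ along $\om$. Take $k_n=k(w_n)^{-1}k(w_n')$.
\end{proof}

\begin{thm}\label{thm:main}
Let $\al$ and $\be$ be amenable systems on injective factors $M$ and $N$ of type {\rm II}$_\infty$ or {\rm III}. Every isomorphism $\Psi\colon D_\al\to D_\be$ is induced by a pair $(v,\si)$ carrying $\al$ to $\be$. If $M=N$ and $\Psi|_\cZ=\id$, then $\si$ is approximately inner.
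\end{thm}
\begin{proof}
The restriction $\Psi|_\cZ$ is an isomorphism of the flows of weights. Such an isomorphism is induced by an isomorphism $M\to N$. This follows from the classification of injective factors \cite{C2,Kr,H2} and the surjectivity of the module map \cite{Ham,ST}. So we may assume that $M=N$ and $\Psi|_\cZ=\id$.

Let $x,y\in\cX$. Apply Theorem \ref{thm:exist} to the isomorphism from the invariant of $x$ to that of $y$, and represent each $u_s$ by unitaries $u_{n,s}\in M$. Then $(u_{n,s}^*)_s\cdot y\to x$ along $\om$. Thus every orbit is dense in $\cX$.

By Lemma \ref{lem:open}, each orbit is homeomorphic to a Polish space $G/G_x$. It is therefore a dense $G_\de$ subset of the closure of $\cX$. By Baire's theorem any two orbits meet. In particular $(\be,\Psi)\in G\cdot(\al,\id)$.
\end{proof}

An action $\al$ of $\cC$ gives maps $j_\al\colon\cC(X,Y)\to D_\al(X,Y)$, where a word in $\Irr(\cC)$ is read as a tensor product. Two actions are \emph{cocycle conjugate} if they become unitarily monoidally isomorphic after conjugation by an isomorphism of the factors. By semisimplicity, a cocycle conjugacy is the same thing as a pair $(v,\si)$ carrying $\al$ to $\be$ whose induced map sends $j_\al$ to $j_\be$. This gives Theorem A.

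\begin{cor}\label{cor:cat}
Two actions $\al,\be$ of an amenable $\cC$ on injective factors of type {\rm II}$_\infty$ or {\rm III} are cocycle conjugate if and only if there is an isomorphism $\Psi\colon D_\al\to D_\be$ with $\Psi\circ j_\al=j_\be$. Every such $\Psi$ is induced by a cocycle conjugacy.
\end{cor}

\section{Applications}

\subsection{Actions of discrete Kac algebras}
Let $\bhG$ be an amenable discrete Kac algebra with $\Irr(\bG)$ countable. Its representation category is amenable \cite[Section 2.7]{NT}. We use the notation of \cite{MT}. An action consists of maps $\al_\pi\colon M\to M\oti B(H_\pi)$, $\pi\in\Irr(\bG)$. In $\tM\rtimes\bhG$ we have $\widetilde\al_\pi(x)=\lambda_\pi(x\oti1)\lambda_\pi^*$ for $x\in\tM$. The adjoint action on $R_\al=\tM'\cap(\tM\rtimes\bhG)$ is
\[
\gamma^\al_\pi(x)=\lambda_\pi^*(x\oti1)\lambda_\pi.
\]
\emph{Strong} cocycle conjugacy means cocycle conjugacy through an approximately inner automorphism.

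\begin{thm}\label{thm:kac}
Let $\al,\be$ be actions of $\bhG$ on an injective factor $M$. They are strongly cocycle conjugate if and only if there is an isomorphism $\Theta\colon R_\al\to R_\be$ that is the identity on $Z(\tM)$ and intertwines $\theta$, the adjoint actions and the dual actions.
\end{thm}
\begin{proof}
A strong cocycle conjugacy induces an isomorphism of the crossed products, and its restriction to $R_\al$ has the stated properties. We prove the converse.

Suppose first that $M$ is infinite. Using rows of isometries, we regard the $\al_\pi$ as an amenable system. It has the same dimensions as $\bG$, so the canonical extension of the action \cite[Appendix]{MT3} agrees with that of the system. For a word $X$, let $H_X$ be the tensor product of the spaces $H_\pi$, and $\lambda_X$ the ordered product of the $\lambda_\pi$. Then
\[
D_\al(X,Y)=\{T\in\tM\oti B(H_X,H_Y)\mid T\widetilde\al_X(x)=\widetilde\al_Y(x)T\text{ for all }x\in\tM\},
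\]
and the inclusion into $D_\al(XU,YU)$ becomes $T\mapsto T\oti1_U$.

Put $J_\al(T):=\lambda_Y^*T\lambda_X$. The dual action $\hat\al$ has fixed point algebra $\tM$. It sends $\lambda_X$ to $\lambda_X\mathbf u_X$, where $\mathbf u_X$ is a representation matrix that does not depend on $\al$. Hence $J_\al$ is a bijection from $D_\al(X,Y)$ onto
\[
\{y\in R_\al\oti B(H_X,H_Y)\mid\hat\al(y)=\mathbf u_Y^*\,y\,\mathbf u_X\}.
\]
It preserves products and adjoints, commutes with $\theta$, and fixes $\cZ$ and the scalar intertwiners of $\bG$. Direct substitution gives
\[
J_\al(\widetilde\al_U(T))=1_U\oti J_\al(T),\qquad J_\al(T\oti1_U)=\gamma^\al_U(J_\al(T)),
\]
where $\gamma_U^\al=\Ad\lambda_U^*$ acts entrywise. Therefore $\Psi:=J_\be^{-1}(\Theta\oti\id)J_\al$ is an isomorphism $D_\al\to D_\be$ that fixes $\cZ$ and the scalar intertwiners.

If $M$ is not of type I, Theorem \ref{thm:main} shows that $\Psi$ is induced by a pair $(v,\si)$ with $\si$ approximately inner. If $M$ is of type I, this holds with $\si=\id$. Indeed, each $\al_X$ is then inner. Put $v_X=\sum_i\Psi(V_i)V_i^*$ for an orthonormal basis $(V_i)$ of $(\id,\al_X)$. Then $\be_X=\Ad v_X\circ\al_X$ and $v_{XY}=v_X\al_X(v_Y)$. Every $T\in D_\al(X,Y)$ is a sum of elements $V'zV^*$ with $V\in(\id,\al_X)$, $V'\in(\id,\al_Y)$ and $z\in\cZ$. So $\Psi(T)=v_YTv_X^*$.

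In both cases, we obtain unitaries $v_\pi\in M\oti B(H_\pi)$ with $\be_\pi=\Ad v_\pi\circ\al'_\pi$, where $\al'=(\si\oti\id)\al\si^{-1}$. For every scalar intertwiner $T\colon H_\kappa\to H_\pi\oti H_{\pi'}$ they satisfy
\[
v_\pi\al'_\pi(v_{\pi'})T=Tv_\kappa.
\]
This is the cocycle identity, so the actions are strongly cocycle conjugate.

If $M$ is finite, apply this to $M\oti B(\ell^2)$, which does not change the invariant. The automorphism $\si$ preserves the trace. So after an inner perturbation it has the form $\si_0\oti\id$. Both actions fix $1\oti B(\ell^2)$, so each $v_\pi$ commutes with this algebra and lies in $M\oti B(H_\pi)$. Finally, $\si_0$ is approximately inner because $M$ is finite and injective.
\end{proof}

For factors of type II$_\infty$ or III, the same proof works for actions on two different factors and without the condition on $Z(\tM)$. It then characterizes cocycle conjugacy.

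\subsection{Minimal actions of compact groups}
A minimal action of a non-trivial second countable compact group $K$ on an injective factor $P$, with $P^K$ infinite, is dual to an action of $\widehat K$ on $P^K$ \cite{Ro}. The factor $P^K$ is injective and not of type I. Two such actions of $K$ are conjugate exactly when the actions of $\widehat K$ are cocycle conjugate. We obtain the following.

\begin{cor}\label{cor:min}
Such actions are classified up to conjugacy by the algebra $(\widetilde{P^K})'\cap\widetilde P$, equipped with $\theta$, the action of $K$ and the adjoint action.
\end{cor}

\subsection{Subfactors}
Let $N\subset M$ be a finite index inclusion of infinite factors. Let $(\gamma,w,x)$ be its standard Q-system in $\End(N)_0$, with $w\in(\id,\gamma)$ and $x\in(\gamma,\gamma^2)$ \cite{L}. Its standard invariant is amenable exactly when the one-element system $\gamma$ is amenable \cite{HI}.

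\begin{cor}\label{cor:sub}
Two finite index inclusions of injective factors of type {\rm II}$_\infty$ or {\rm III} with amenable standard invariants are isomorphic if and only if there is an isomorphism $\Psi\colon D_\gamma\to D_{\gamma'}$ with $\Psi(w)=w'$ and $\Psi(x)=x'$.
\end{cor}
\begin{proof}
By \cite{L}, the inclusions are isomorphic if and only if there are an isomorphism $\si\colon N\to N'$ and a unitary $v\in N'$ with
\[
\gamma'=\Ad v\circ\si\gamma\si^{-1},\qquad w'=v\si(w),\qquad x'=v\,\si\gamma\si^{-1}(v)\,\si(x)v^*.
\]
These relations say that $(v,\si)$ carries $\gamma$ to $\gamma'$ and induces such a $\Psi$. Apply Theorem \ref{thm:main}.
\end{proof}

\section{Related problems}

We have shown that the invariant is complete and that all its isomorphisms lift. We have not determined which abstract pairs $(D,\theta)$ occur as invariants. For actions with normal modular part, models are constructed in \cite{MT}.

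We also do not treat injective algebras with non-trivial center. Factoriality is used in Lemma \ref{lem:family}, where the averages must be scalars, and in Section 3. Removing it would allow one to treat non-minimal actions of compact groups by duality.

\end{document}
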